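\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{teor}{Theorem}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{lem}[teor]{Lemma}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\1}{\mathbf 1}

\begin{document}
\title{The random multi-index assignment problem: the extremal process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the best solutions of the random axial assignment problem with a fixed, large number of indices. We prove that their costs, seen from the optimum, converge to a Poisson process with exponential intensity seen from its first point. The low-temperature Gibbs weights converge to a Poisson--Dirichlet law, and any two distinct nearly optimal solutions share the same explicit fraction of their edges. This establishes, for many indices, the frozen energy landscape predicted by Martin, M\'ezard and Rivoire. The proof combines a contraction principle on a Poisson tree, its stability under a weak coupling of two solutions, and a Stein-type identity.
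\end{abstract}
\maketitle

\section{Introduction and main results}

Let $V$ be the union of disjoint sets $V_1,\dots,V_d$ of $n$ vertices each. An \emph{edge} is an element $\bv$ of $V_1\times\dots\times V_d$, and an \emph{assignment} is a set of $n$ disjoint edges. Give the edges independent exponential costs $\xi_\bv$ of mean $n^{d-1}$, so that the cheapest edges at a vertex have costs of order one. The cost of an assignment is
\[
X(M)=\sum_{\bv\in M}\xi_\bv .
\]
We list the costs of all assignments as $W_1<W_2<\cdots$, and let $n\to\infty$ with $d$ fixed.

For $d=2$, Aldous \cite{A} proved that $W_1/n\to\pi^2/6$, and that nearly optimal assignments nearly coincide with the optimal one; see \cite{Mo,Sh} for recent work on fluctuations and on positive temperature. For $d\ge3$, Frieze and Sorkin \cite{FS} located $W_1$ between the orders $n$ and $n\log n$. Frankston, Kahn, Narayanan and Park \cite{FKNP} closed this gap:
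\begin{equation}\label{fknp}
\E W_1\le C_d\,n .
\end{equation}
Martin, M\'ezard and Rivoire \cite{MMR1,MMR2} predicted much more by the cavity method. For $d\ge 3$ the model should freeze at the temperature where its replica symmetric entropy vanishes. The best assignments should be isolated from one another, and should behave like the lowest levels of Derrida's random energy model \cite{D}. This concerns differences of order one between costs of order $n$, and we know of no rigorous result on it. We prove it here for large $d$.

The constants come from a distributional fixed point. Let $(\xi_i)$ be a Poisson process of rate one on $\mathbb R_+$, and consider the equation
\begin{equation}\label{rde}
Y\overset{\rm law}{=}\frac{S^{-1}}{\E S^{-1}},\qquad S=\sum_i\beta e^{-\beta\xi_i}G_i,\qquad G_i=\prod_{j=1}^{d-1}Y_{ij},
\end{equation}
where the $Y_{ij}$ are independent copies of $Y\ge0$. Set
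\[
p_i(\beta)=\frac{\beta e^{-\beta\xi_i}G_i}{S},\qquad \mathsf w(\beta)=\E\sum_i\xi_ip_i(\beta),\qquad \kappa(\beta)=\E\sum_i\xi_ip_i(\beta)^2 .
\]
Throughout the paper $d\ge d_0$, a sufficiently large absolute constant, and $\beta_+=e^{4-d}$.

\begin{prop}[The fixed point]\label{fix}
For $0<\beta\le\beta_+$, equation \eqref{rde} has a unique solution of variance at most $d^{-11}$. The function $\mathsf w$ is continuous and strictly decreasing, and
\begin{equation}\label{kappa}
\mathsf w(\beta)=1/\beta+\kappa(\beta),\qquad 0\le\kappa(\beta)\le1 .
\end{equation}
\end{prop}

For $w\ge e^{d-3}$ define the annealed and the replica symmetric entropy by
\[
\sigma_0(w)=\log w-(d-2),\qquad \sigma(w)=\sigma_0(w)-\int_w^\infty\Big(\mathsf w^{-1}(u)-\frac1u\Big)du .
\]
Thus $\sigma'=\mathsf w^{-1}$, and $0\le\sigma_0-\sigma\le2/w$ by \eqref{kappa}. Let $w_*$ be the unique zero of $\sigma$, and put
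\[
\beta_*=\mathsf w^{-1}(w_*),\qquad q_*=\E\sum_ip_i(\beta_*)^2 .
\]
Both $w_*$ and $1/\beta_*$ equal $e^{d-2}+O(1)$.

\begin{teor}[Extremal process]\label{main}
Let $x_1<x_2<\cdots$ be a Poisson process on $\mathbb R$ with intensity $e^{\beta_*x}dx$. Then, weakly,
\[
\lim_{n\to\infty}\sum_i\delta_{W_i-W_1}=\sum_i\delta_{x_i-x_1}.
\]
In particular, the gaps $W_{i+1}-W_i$ converge jointly to independent exponentials of rates $i\beta_*$. For $b>\beta_*$, the Gibbs weights $e^{-bW_i}/\sum_je^{-bW_j}$ converge to the Poisson--Dirichlet law $\mathrm{PD}(\beta_*/b,0)$.
\end{teor}

\begin{teor}[Rigidity of overlaps]\label{rigid}
For every $\varepsilon>0$ there is $\delta>0$ such that, with probability tending to one, \emph{all} pairs of distinct assignments $M,M'$ of cost at most $W_1+\delta n$ satisfy
\[
\Big|\frac{|M\cap M'|}n-q_*\Big|\le\varepsilon,\qquad\Big|\frac{X(M\cap M')}n-\kappa(\beta_*)\Big|\le\varepsilon .
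\]
\end{teor}

We have not tried to optimize $d_0$, and the method does not reach $d=3$.

The mechanism is the following. \emph{The tree-like neighbourhood of an edge prescribes how often good assignments use that edge. Beyond these frequencies, two good assignments have nothing in common.} The trees therefore shift all low costs by one random amount, and what remains is Poissonian.

We take this picture from the work of Kistler, Schertzer and Schmidt \cite{KSS} on oriented first passage percolation on the hypercube. They isolate the tree-like part of the environment, identify its effect by an $L^2$-contraction for a Poisson sum like $S$, and treat the rest by Stein's method. In their model the trees sit at the two ends of the paths. Here there is a tree at every vertex, and the trees change even the leading order of $W_1$. Poisson extremes are also known for the pure spherical spin glass \cite{SZ}, and a two-valued overlap for random regular NAE-SAT \cite{NSS}. In both of those models, unlike ours, a first moment gives the correct leading order.

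\section{Strategy of proof}

The letter $C$ denotes absolute constants, and $c>0$ may depend on all fixed parameters. For Poisson processes we use the Mecke formula and the Poincar\'e and Harris inequalities \cite{LP}. As an input we need the leading order, which is proved in Section \ref{s:first}.

\begin{prop}\label{first}
$W_1/n\to w_*$ in probability. For $w>w_*$ and $\iota>0$, with probability tending to one at most $e^{n(\sigma(w)+\iota)}$ assignments cost less than $wn$.
\end{prop}

Theorem \ref{main} follows from this and Theorem \ref{rigid} by integration by parts. The resulting identity is of the Ghirlanda--Guerra type \cite{GG}, and its link with Poisson--Dirichlet weights is classical \cite{T}.

\begin{proof}[Proof of Theorem \ref{main}]
Fix $b>\beta_*$. Let $\langle\cdot\rangle_b$ average over independent assignments $M^1,M^2,\dots$ drawn with probability proportional to $e^{-bX(M)}$. By concavity $\sigma(w)\le\beta_*(w-w_*)$, and very large costs are controlled by $\E\sum_Me^{-bX(M)/2}\le(2/b)^n$. Proposition \ref{first} thus gives $X(M^1)/n\to w_*$ in probability. By Theorem \ref{rigid} and \eqref{kappa},
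\begin{equation}\label{two}
X(M^1\cap M^l)/n-\kappa(\beta_*)-\beta_*^{-1}\1\{M^1=M^l\}\longrightarrow0
\end{equation}
in probability, for every $l\ge1$.

Let $g$ be a function of the partition of $\{1,\dots,k\}$ defined by the equalities among $M^1,\dots,M^k$. Let $\chi$ be smooth, compactly supported and equal to one near $w_*$. Put $\tilde g=g\,\chi(X(M^1)/n)$ and $\Phi_\bv=\langle\tilde g\,\1\{\bv\in M^1\}\rangle_b$. Stein's identity for the exponential law reads $\E\,\partial_{\xi_\bv}(\xi_\bv\Phi_\bv)=n^{1-d}\,\E\,\xi_\bv\Phi_\bv$. Summing it over $\bv$,
\[
\E\Big\langle\tilde g\Big[n-b\sum_{l\le k}X(M^1\cap M^l)+bk\,X(M^1\cap M^{k+1})\Big]\Big\rangle_b=O(1).
\]
Divide by $n$ and insert \eqref{two}. The terms containing $\kappa$ cancel. With $m=\beta_*/b$ and $N=\#\{l\le k:M^l=M^1\}$, we are left with
\[
\E\big\langle g\,\1\{M^{k+1}=M^1\}\big\rangle_b=\E\Big\langle g\,\frac{N-m}k\Big\rangle_b+o(1).
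\]
By symmetry the same holds with any $M^l$, $l\le k$, in place of $M^1$. This is the seating rule of the $(m,0)$ Chinese restaurant process, so the partitions converge to that process. By Kingman's continuity theorem, the ranked Gibbs weights converge to $\mathrm{PD}(m,0)$. The latter is the law of the normalized sequence $(\Gamma_i^{-1/m})$, where $(\Gamma_i)$ is a Poisson process of rate one; see \cite[Chapters 2--4]{P}. Taking logarithms of ratios, the $W_i-W_1$ converge jointly to $\beta_*^{-1}\log(\Gamma_i/\Gamma_1)$, as claimed.
\end{proof}

The work lies in Theorem \ref{rigid}. Assignments cannot be modified locally, so we relax the model. Let $\cP$ consist of independent Poisson processes of costs, one on each edge, of rate $n^{1-d}$. A \emph{point} $a\in\cP$ has an edge and a cost $\xi_a$, and the first points on the edges give the original model. A \emph{matching} $M$ is a set of points with disjoint edges, and $U(M)$ is its set of uncovered vertices. Let $\cM(w)$ be the set of matchings with $X(M)\le wn$ and $|U(M)|\le n/\log^{1/4}n$. We call an event \emph{likely} if it fails with probability $O(n^{-c})$.

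Fix a large $\bar w$, and put $\beta_-=1/(2\bar w)$ and $z_n=e^{-\sqrt{\log n}}$. Define $\psi$ by $\psi(0)=0$ and $\psi'(x)=\min(\beta_+,\beta_-+n^{-3/4}x_+)$. For $w\in[e^{d-3},\bar w]$ and $z\in[z_n,ez_n]$, set
\[
\omega_{w,z}(M)=z^{|U(M)|}e^{-\psi(X(M)-wn)},\quad Z(w,z)=\sum_M\omega_{w,z}(M),\quad F_n(w)=\frac1n\E\log Z(w,z_n).
\]
This is a generalized canonical ensemble, as in \cite{CETT}: the convex penalty holds the cost near $wn$. We shall study pairs of matchings with law
\begin{equation}\label{pair}
\bP(M^1,M^2)=\mathcal Z^{-1}\,\omega_{w_1,z_1}(M^1)\,\omega_{w_2,z_2}(M^2)\,e^{H(M^1,M^2)} .
\end{equation}
Here $H$ is a nonrandom function that changes by at most $\mu\le1$ when a point is added to either matching. Write $\langle\cdot\rangle$ for the average under $\bP$. For $r=1,2$, put $U^r=U(M^r)$ and
\begin{equation}\label{means}
\beta_r=\E\big\langle\psi'(X(M^r)-w_rn)\big\rangle,\qquad\epsilon_r=\E\big\langle|U^r|/(dn)\big\rangle .
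\end{equation}
Let $\eta(w)=(\log w)^{-40}$ and $\gamma(w)=(\log w)^{-41}$. A sequence of parameters is called
\begin{itemize}
\item \emph{regular} if the quantities averaged in \eqref{means} have mean absolute deviation at most $n^{-1/20}$ under $\E\langle\cdot\rangle$;
\item \emph{liquid} if it is likely that, with probability $1-e^{-cn}$, two independent samples $(M^1,M^2)$ and $(\tilde M^1,\tilde M^2)$ from $\bP$ satisfy, for $r=1,2$,
\begin{equation}\label{liquid}
M^r\in\cM(2w_r),\qquad|M^r\cap\tilde M^r|\le\eta(w_r)n,\qquad|M^1\cap M^2|\le\eta(w_r)n .
\end{equation}
\end{itemize}
The solutions of \eqref{rde} will be built on one tree for all $\beta$, so the $p_i(\beta)$ are jointly defined.

\begin{prop}[Stability]\label{stab}
Let the parameters be regular and liquid, with $\mu\le\min_r(\log w_r)^{-12}$. The following hold, with constants in $O(\cdot)$ that depend only on $d$.
\begin{itemize}
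\item[(a)] $\epsilon_r\le z_r$ for large $n$.
\item[(b)] If $|\varphi(\xi)|\le1+\beta_1\xi$, then
\begin{align*}
\frac1n\E\Big\langle\sum_{a\in M^1}\varphi(\xi_a)\Big\rangle&=\E\sum_i\varphi(\xi_i)p_i(\beta_1)+O(\mu)+o(1),\\
\frac1n\E\Big\langle\sum_{a\in M^1\cap M^2}\varphi(\xi_a)\Big\rangle&=\E\sum_i\varphi(\xi_i)p_i(\beta_1)p_i(\beta_2)+O(\mu)+o(1).
\end{align*}
\item[(c)] Let $\mu,\delta$ be small in terms of $d$. If $X(M^r)\ge(1-\delta)w_rn$ with probability tending to one, then $\mathsf w(\beta_r)=w_r(1+O(\mu+\delta))+o(1)$.
\end{itemize}
\end{prop}

For $H=0$, this identifies the derivative of $F_n$ and leads to Proposition \ref{first}. For Theorem \ref{rigid}, suppose that one nearly optimal pair has the wrong overlap. A thinning argument shows that exponentially many such pairs exist at a slightly higher cost. A weak coupling $H$ then makes them typical while keeping the parameters liquid, and this contradicts (b).

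\section{Proofs}

\subsection{The contraction}
Put $\alpha=d^{-3}$. A function of a Poisson process is \emph{increasing} if adding a point cannot lower it, and \emph{decreasing} if adding a point cannot raise it.

\begin{lem}\label{poisson}
Let the points $\xi_i$ carry i.i.d.\ marks, and let $\beta\le\beta_+$.
\begin{itemize}
\item[(a)] Suppose that a mark is good with probability at least $1-\alpha$. Let $\Sigma$ be the sum of $\beta e^{-\beta\xi_i}$ over all good points except the first. Then $\Sigma$ is increasing, and $\E\Sigma^{-k}\le(1+C\alpha)^k$ for integers $1\le k\le d^5$.
\item[(b)] Let $\Phi\ge0$ be decreasing with $\E\Phi^d\le2^d$, and let $|\Delta|\le\bar\Delta$ with $\bar\Delta$ increasing. Then $\E\Phi\Delta^2\le4\E\Delta^2+2^{2-d}\E\bar\Delta^2$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The values $e^{-\beta\xi_i}$ at good points form a Poisson process on $(0,1]$ of intensity $\theta\,dx/x$, with $\theta\ge(1-\alpha)/\beta$. Since $\int_0^1(1-e^{-ux})\,dx/x\ge\log(1+u)$, their sum $\Sigma_0$ satisfies $\E e^{-u\Sigma_0}\le(1+u)^{-\theta}$. Integration against $u^{k-1}/(k-1)!$ gives $\E\Sigma_0^{-k}\le(\theta-k)^{-k}$. Now $\Sigma/\beta$ is the largest value times an independent copy of $\Sigma_0$, and the largest value has $(-k)$-th moment $\theta/(\theta-k)$. The bound follows because $k\beta\le\alpha$.

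(b) The function $\Phi\1\{\Phi>4\}$ is decreasing and has mean at most $2^{2-d}$. Apply Harris' inequality to it and $\bar\Delta^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fix}]
Let $\mathbb T$ be the Poisson hypertree: its root lies in edges of costs $\xi_i$, and the other $d-1$ vertices of each edge are roots of independent copies of $\mathbb T$. Let $\mathcal C\subset L^2(\mathbb T)$ be the closed set of nonnegative functions with mean one and variance at most $d^{-11}$. For $Y\in\mathcal C$, form $S$ from the values of $Y$ on the subtrees, and put $T_\beta Y=S^{-1}/\E S^{-1}$.

The $G_i$ have variance at most $2d^{-10}$, so $G_i\ge1-\alpha$ with probability at least $1-\alpha/2$. By Lemma \ref{poisson}(a),
\begin{equation}\label{negmom}
\E S^{-k}\le(1+C\alpha)^k\qquad(k\le d^5).
\end{equation}
Moreover $\E S=1$ and $\operatorname{Var}S\le\beta\le C2^{-d}$. Hence $\E S^{-1}\ge1$, and Lemma \ref{poisson}(b) with $\Phi=S^{-2}$, $\Delta=S-1$ and $\bar\Delta=S+1$ gives $\|S^{-1}-1\|_2^2\le C2^{-d}$. So $T_\beta$ maps $\mathcal C$ into itself.

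Take also $Y'\in\mathcal C$ and $\beta\le\beta'\le\min(2\beta,\beta_+)$, and let $h=d\|Y-Y'\|_2+(\beta'-\beta)/\beta$. Telescoping gives $\|G_i-G_i'\|_2\le2d\|Y-Y'\|_2$. The Poisson sum $S-S'$ is centred and has variance at most $C\beta h^2$. The sum of the absolute values of its terms has second moment at most $Ch^2$. Lemma \ref{poisson}(b), with $\Phi=(SS')^{-2}$, yields
\[
\|T_\beta Y-T_{\beta'}Y'\|_2\le3\|1/S-1/S'\|_2\le C2^{-d/2}h .
\]
Thus $T_\beta$ has a unique fixed point $Y_\beta\in\mathcal C$. The same estimate for optimal couplings gives uniqueness in law. It also shows that $Y_\beta\in L^2$ and $\hat\lambda_\beta=\E S^{-1}$ have local Lipschitz constants at most $C/\beta$.

Let $R$ be $\beta\hat\lambda_\beta$ times a product of $d$ independent copies of $Y_\beta$, and let $\pi(\xi)=Re^{-\beta\xi}/(1+Re^{-\beta\xi})$. By Mecke's formula,
\[
1=\E\int\pi\,d\xi,\qquad\mathsf w=\E\int\xi\pi\,d\xi,\qquad\kappa=\E\int\xi\pi^2d\xi .
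\]
Since $\pi'=-\beta\pi(1-\pi)$, integration by parts gives $\mathsf w-\kappa=1/\beta$. Next, $\kappa=\beta^{-2}\E K(R)$, where $K(x)=\int_0^\infty u\,(x/(e^u+x))^2du$ satisfies $K(0)=0$ and $0\le K'(x)\le x/2$. We have $\|R\|_2\le2\beta$, and $R\in L^2$ is $Cd$-Lipschitz in $\beta$. Hence $\kappa\le1$, and $\kappa$ has local Lipschitz constant at most $Cd/\beta<\beta^{-2}/2$. So $\mathsf w$ is continuous and strictly decreasing.
\end{proof}

\subsection{Regular and liquid parameters}
Adding a point $a$ to $M^1$ or $M^2$ multiplies the weight in \eqref{pair} by at most
\begin{equation}\label{insert}
t_a=z_n^{-d}e^{1-\beta_-\xi_a}.
\end{equation}
Hence $\bP(a\in M^r)\le t_a$, and adding $a$ to $\cP$ raises $\log\mathcal Z$ by at most $2\log(1+t_a)$. By Poincar\'e's inequality,
\begin{equation}\label{var}
\operatorname{Var}\log\mathcal Z\le n^{1+o(1)},\qquad\operatorname{Var}\log Z\le n^{1+o(1)}.
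\end{equation}

\begin{lem}\label{regular}
Fix $r$, $H$ and the parameters of the other matching. The regularity bounds for $M^r$ hold for all $(w_r,\log z_r)$ outside a set of Lebesgue measure $o(1)$, uniformly.
\end{lem}

\begin{proof}
With $t=w_rn$ we have $\partial_t\log\mathcal Z=\langle\psi'\rangle$ and $\partial_t^2\log\mathcal Z=\operatorname{Var}_\bP(\psi')-\langle\psi''\rangle$. So the average of $\operatorname{Var}_\bP(\psi')$ over $t$ is $O(n^{-3/4})$. The function $\Psi=\log\mathcal Z+n^{-3/4}t^2/2$ is convex, whence
\[
|\Psi'(t)-\E\Psi'(t)|\le\E\Psi'(t+h)-\E\Psi'(t-h)+h^{-1}\sum_{u\in\{t,t\pm h\}}|\Psi(u)-\E\Psi(u)| .
\]
For $h=n^{5/8}$, \eqref{var} shows that the right side has mean at most $n^{-1/8+o(1)}$ on average over $t$. The same argument, with $h=n^{-1/4}$, applies to the convex function $\log z_r\mapsto n^{-1}\log\mathcal Z$. Its first two derivatives are $\langle|U^r|\rangle/n$ and $\operatorname{Var}_\bP|U^r|/n$. Markov's inequality concludes the proof.
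\end{proof}

\begin{lem}[First moments]\label{annealed}\
\begin{itemize}
\item[(a)] $\E Z(w,z)\le e^{n\sigma_0(w)+o(n)}$. For $x>0$, the matchings of cost above $(1+x)wn$ contribute at most $e^{n(\sigma_0(w)-x)+o(n)}$ to this mean. Those with $|U|>n/\log^{1/4}n$ contribute a superexponentially small amount.
\item[(b)] The expected number of pairs in $\cM(w)$ with $\rho n$ common points is at most
\[
\exp\big(n[(2-\rho)\sigma_0(w)-\rho(1-\rho)(d-4+\log\rho)]+o(n)\big).
\]
\item[(c)] Call such a pair \emph{close} if $\rho\ge1-e^{-3}$, and let $w\le e^d$. It is likely that every member of $\cM(w)$ is close to at most $e^{o(n)}$ others, and that no two distinct perfect matchings in $\cM(w)$ are close.
\end{itemize}
\end{lem}

\begin{proof}
(a) We have $\psi(y)\ge(y+y_+)/w-o(n)$. The sum of $z^{|U|}e^{-(X-wn)/w}$ over matchings with $m$ points has mean $z^{d(n-m)}\binom nm^d(m!/n^m)^{d-1}e^nw^m$. The three claims follow from Stirling's formula.

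(b) For perfect matchings with $j=\rho n$ common points, integration over the cost of the common part gives the mean
\[
\binom nj\Big(\frac{n!\,(n-j)!}{n^{2n-j}}\Big)^{d-1}\binom{2n-2j}{n-j}\frac{(wn)^{2n-j}}{(2n-j)!}.
\]
Allowing $o(n)$ uncovered vertices changes this by a factor $e^{o(n)}$. The exponential rate is $(2-\rho)\sigma_0(w)$ plus
\[
-\rho\log\rho+(d-2)(1-\rho)\log(1-\rho)+\big[(1-\rho)\log4-(2-\rho)\log(2-\rho)\big].
\]
These three terms are at most $\rho(1-\rho)$ times $1-\log\rho$, $2-d$ and $1$, respectively.

(c) If perfect $M,M'$ share $n-j$ points, then $M\setminus M'$ and $M'\setminus M$ are disjoint matchings of size $j$ on the same vertices, each of cost at most $wn$. The expected number of such structures is
\[
\binom nj^d\Big[\Big(\frac{j!}{n^j}\Big)^{d-1}\frac{(wn)^j}{j!}\Big]^2\le\big[(j/n)^{d-4}w^2\big]^j .
\]
The sum over $1\le j\le e^{-3}n$ is $O(1/n)$. With $o(n)$ uncovered vertices allowed, it is $e^{o(n)}$. Since $M$ and the structure determine $M'$, both claims follow.
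\end{proof}

By (a) and \eqref{var}, if $F_n(w)\ge0$ then for each $z$ we have $\log Z(w,z)=nF_n(w)+o(n)$, both in mean and on a likely event.

We shall use the following invariance twice. Keep each point of $\cP$ with probability $p$, and multiply its cost by $p$. The resulting process $\cP^{(p)}$ has the law of $\cP$.

\begin{lem}\label{crit}\
\begin{itemize}
\item[(a)] Let $F_n(w)\ge0$ and $\delta\in(0,1)$. It is likely that the matchings of cost at most $(1-\delta)wn$ have total weight at most $e^{n(F_n(w)-\delta/2)+o(n)}$.
\item[(b)] Let $\phi\ge\max(c,\sigma_0(w_r)-\gamma(w_r))$. Suppose it is likely that
\[
\bP(M^r=M)\le e^{-\phi n}\min(1,\omega_{w_r,z_r}(M))
\]
for all $M$ outside a set of probability $e^{-cn}$. Then the first two requirements in \eqref{liquid} hold, even with $(1+2\gamma(w_r))w_r$ in place of $2w_r$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Take $p=1-\delta$. By Lemma \ref{annealed}(a) we need only consider matchings with $|U|=o(n)$. Those in question in $\cP^{(p)}$ come from matchings of $\cP$ of cost at most $wn$. Each of these survives with probability at most $e^{-\delta n+o(n)}$, and its weight grows by a factor at most $e^{\beta_-\delta wn}\le e^{\delta n/2}$. Apply Markov's inequality given $\cP$.

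(b) Drop the index $r$, and put $w'=(1+2\gamma)w$. By Lemma \ref{annealed}(a), we may restrict to $\cM(w')$, and $0\le\sigma_0(w')\le\phi+3\gamma$. By Lemma \ref{annealed}(b), the probability of overlap $\rho n$ has exponential rate at most
\begin{equation}\label{rate}
6\gamma-\rho\sigma_0(w')-\rho(1-\rho)(d-4+\log\rho)\le6\gamma-\rho(1-\rho)(\log w-2+\log\rho).
\end{equation}
This is negative for $\eta\le\rho\le1-e^{-3}$. For close pairs, the left side is negative if $w'>e^d$. If $w'\le e^d$, close pairs have probability at most $e^{-\phi n+o(n)}$ by Lemma \ref{annealed}(c).
\end{proof}

\subsection{Stability of the fixed point}
We prove Proposition \ref{stab}. The use of a contraction to close a cavity recursion goes back to Talagrand's work at high temperature \cite{T}. Here the smallness it requires comes from \eqref{liquid}.

For a fixed finite $T\subset V$ and $A=V\setminus T$, let $\bP_A=\bP(\,\cdot\mid T\subset U^1\cap U^2)$. This law depends only on the points inside $A$. By \eqref{insert}, the conditioning event has probability at least $\prod_{v\in T}(1+\sum_{a\ni v}t_a)^{-2}$, which is likely $n^{-o(1)}$. So $\bP_A$ inherits regularity, with errors $O(n^{-c})$. We also get $n^{-o(1)}\le\epsilon_r=o(1)$. Regularity will be used through the bound
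\begin{equation}\label{linear}
\big|e^{\psi(x)-\psi(x+\xi)}-e^{-\beta_r\xi}\big|\le e^{-\beta_-\xi}\big(\xi|\psi'(x)-\beta_r|+\xi^2n^{-3/4}\big).
\end{equation}

The \emph{status} of a vertex records whether it lies in $U^1$ and in $U^2$. Let $\tau$ be uniform on $\{0,\dots,\lfloor n^{1/4}\rfloor\}$, and let $\Theta$ be the union of $2\tau$ independent uniform edges. A \emph{state} $s$ is a list of the statuses on $\Theta$, and $\bP_A^s$ is $\bP_A$ conditioned on $s$. Let $\bE_A$ average over $\cP$, $\Theta$ and $s\sim\bP_A$; the word ``likely'' now refers to this law.

We use the pinning lemma \cite{M,CKPZ}: \emph{under $\bP_A^s$, the statuses of the $2d$ vertices of two further uniform edges are independent, up to $O(n^{-1/8})$ in expected total variation.} Indeed, the conditional mutual informations between a uniform vertex and successive pairs of edges sum to at most $\log4$. The chain rule and Pinsker's inequality then give the claim.

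There are $e^{o(n)}$ states, so it is likely that $\bP_A^s\le e^{o(n)}\bP$. Then \eqref{liquid} holds for $\bP_A^s$ too. For nonempty $J\subset\{1,2\}$, a vertex $u$ and a tuple $\bu$, define the \emph{fields}
\[
Y_J(u)=\frac{\bP_A^s(u\in U^r\text{ for all }r\in J)}{\prod_{r\in J}\epsilon_r},\qquad G_J(\bu)=\prod_{u\in\bu}Y_J(u),
\]
and set $\lambda_r=(\epsilon_r/z_r)^d/\beta_r$. By regularity, it is likely that $Y_r$ has average $1+o(1)$ on each part. All fields are at most $n^{o(1)}$, so unlikely events contribute $o(1)$ to their moments. We discard such events without comment. A \emph{$j$-tuple} has one vertex in each part other than $V_j$.

\begin{lem}[Flatness]\label{flat}
The following is likely, for $r=1,2$. For every $j$, a fraction at least $1-\alpha/2$ of the $j$-tuples satisfy $\lambda_rG_r(\bu)\ge1-\alpha/2$. For at least one $j$, called \emph{special}, this holds with the lower bound $(1-\alpha/2)\lambda_r^{1/d}$.
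\end{lem}

\begin{proof}
Take $r=1$ and drop this index. Put $\ell=\log w\ge d-3$, $L=\ell^{12}w$ and $h=\ell^{-26}$. All sums run over the points in $A$ of cost at most $L$. Let
\[
p_a=\bP_A^s(a\in M^1),\qquad y_a=\lambda\beta e^{-\beta\xi_a}\prod_{u\in a}Y(u).
\]
By \eqref{liquid}, $\sum p_a\ge(1-3\ell^{-12})n$, while $\sum p_a^2$ and $\sum\bP_A^s(a\in M^1\cap M^2)$ are at most $2\ell^{-40}n$.

We first compare $p_a$ with $y_a$, ignoring the $o(n)$ points that meet $\Theta$. Let $\bar p_a=\bP_A^s(a\in M^1\cup M^2)$ and $\pi_{a,u}=\bP_A^s(a\in M^2\mid u\in U^1)$. The field of the state $s$ in $\cP\setminus\{a\}$ is, for $u\in a$,
\[
Y^-(u)=Y(u)(1-\pi_{a,u})/(1-\bar p_a).
\]
Inserting $a$ into $M^1$ gives
\[
\bP_A^s(a\in M^1\setminus M^2)=e^{O(\mu)}(1-\bar p_a)\,\lambda\beta e^{-\beta\xi_a}\prod_{u\in a}Y^-(u)+\mathrm{err}_a .
\]
Here $|\mathrm{err}_a|$ is at most $n^{o(1)}$ times the errors in \eqref{linear} and in the pinning lemma, computed in $\cP\setminus\{a\}$. Adding $a$ multiplies the probability of $s$ by at most $(1+t_a)^2$. Mecke's formula therefore gives $\bE_A\sum|\mathrm{err}_a|\le n^{1-c}$.

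Call $a$ \emph{plain} if $\bar p_a$ and all $\pi_{a,u}$, $u\in a$, are at most $\ell^{-13}$. The sum of $|p_a-y_a|$ over plain points is then at most $C\ell^{-12}n$. Since $\sum\bar p_a\le2n$ and $\sum_{a\ni u}\pi_{a,u}\le1$, at most $C\ell^{14}n$ points are not plain. Their $p_a$ sum to at most $C\ell^{-13}n$, by Cauchy--Schwarz. Finally, the $p_a$ exceeding $h/2$ sum to at most $4\ell^{-14}n$. Altogether,
\begin{equation}\label{bp}
\sum|p_a-y_a\wedge h|+h\,\#\{a:y_a\ge h\}\le C\ell^{-12}n .
\end{equation}
As $\sum_{a\ni u}p_a\le1$, every $I\subset A\cap V_j$ satisfies
\begin{equation}\label{mass}
\Big|\sum_{a\text{ meets }I}y_a\wedge h-|I|\Big|\le C\ell^{-12}n .
\end{equation}

Let $I_j^-$ and $I_j^+$ be the $\lceil\ell^{-5}n\rceil$ vertices of $A\cap V_j$ with the smallest and the largest fields. Put $\theta_j^-=\max_{I_j^-}Y$ and $\theta_j^+=\min_{I_j^+}Y$. With $\bu_a$ the $j$-tuple of $a$, set
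\[
m(I)=\sum_{a\text{ meets }I}\min\big(h,\lambda\beta e^{-\beta\xi_a}\theta_j^-G(\bu_a)\big).
\]
By \eqref{bp} and \eqref{mass},
\begin{equation}\label{compare}
m(I_j^-)\ge|I_j^-|-C\ell^{-12}n,\qquad m(I_j^+)\le(\theta_j^-/\theta_j^+)|I_j^+|+C\ell^{-12}n .
\end{equation}
These two sums are nearly equal, whatever the fields are. To see this, condition on all pairs $(\bu_a,\xi_a)$, of which there are likely at most $2Ln$. The endpoints in $V_j$ remain independent and uniform. By Sauer's lemma for half-spaces, there are at most $(CL)^{dn}\le e^{C\ell^2n}$ sets of the form $\{a:\sum_{u\in\bu_a}x_u>\beta\xi_a\}$ with $x\in\mathbb R^V$. By Bernstein's inequality and a union bound, the following is likely for every such set and every $I$: the number of its points meeting $I$ differs from its mean $\nu$ by at most $\ell^{-5}\nu+C\ell^7n$. The level sets of the summand in $m$ have this form. Integrating over the levels in $(0,h)$,
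\[
m(I_j^-)\le(1+C\ell^{-5})\,m(I_j^+)+Ch\ell^7n .
\]
With \eqref{compare}, this gives $\theta_j^+\le(1+C\ell^{-5})\theta_j^-$.

By \eqref{mass}, the points avoiding every $I_j^+$ have $\sum y_a\ge(1-C\ell^{-4})n$. It is likely that $\sum\beta e^{-\beta\xi_a}\le(1+o(1))n$. Hence $\lambda\prod_j\theta_j^-\ge1-C\ell^{-4}$. Also $\theta_j^-\le1+2\ell^{-5}$, since the fields have average $1+o(1)$. Therefore $\lambda\prod_{i\ne j}\theta_i^-$ is at least $1-C\ell^{-4}$ for every $j$. It is at least $(1-C\ell^{-4})\lambda^{1/d}$ for the $j$ minimizing $\theta_j^-$. The $j$-tuples avoiding all $I_i^-$ thus have the required properties.
\end{proof}

Now fix $v\in A\cap V_j$, and let $B=A\setminus\{v\}$. The points at $v$ form a Poisson process $(\xi_i)$ of rate one, marked by uniform $j$-tuples $\bu_i$ and independent of $\bP_B$. Write $\E_v$ for the average over them. Given a state $s$, let $G_{J,i}$ be $G_J(\bu_i)$ computed in $B$, or zero if $\bu_i\not\subset B$. With $c_{r,i}=\lambda_r\beta_re^{-\beta_r\xi_i}$, put
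\[
S_r=\epsilon_r+\sum_ic_{r,i}G_{r,i},\qquad Q=S_1S_2+\sum_ic_{1,i}c_{2,i}(G_{12,i}-G_{1,i}G_{2,i}),
\]
and $\bar Q=\sum_s\bP_B(s)\,Q$. When expanded, $Q$ has one nonnegative term for each way of treating $v$ in the two matchings.

\begin{lem}[Cavity equations]\label{cavity}
On a likely event, and up to factors $e^{O(\mu)+o(1)}$, the law of the state and the fields of $A$ at $v$ are
\[
\bP_A(s)=\bP_B(s)\frac Q{\bar Q},\qquad Y_1(v)=\frac{S_2}Q,\qquad Y_2(v)=\frac{S_1}Q,\qquad Y_{12}(v)=\frac1Q .
\]
Up to such factors and $O(n^{-c})$ in total variation, each way of treating $v$ has $\bP_A^s$-probability equal to its share of $Q$. The fields of $A$ and $B$ differ by $O(n^{-c})$ on average over the vertices.
\end{lem}

\begin{proof}
Consider the measure $\epsilon_1\epsilon_2\bP_A/\bP_A(v\in U^1\cap U^2)$. By \eqref{insert}, the pairs using a point at $v$ that meets $\Theta$ have expected mass $O(n^{-c})$. For the other pairs, deleting the points at $v$ does not change the state. So the pairs with state $s$ that use the $i$-th point in $M^1$ and the $k$-th point in $M^2$ have mass
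\[
e^{O(\mu)}\,\epsilon_1\epsilon_2(z_1z_2)^{-d}e^{-\beta_1\xi_i-\beta_2\xi_k}\,\bP_B(s)\,\bP_B^s(\bu_i\subset U^1,\bu_k\subset U^2),
\]
up to the error \eqref{linear}. By the pinning lemma in $B$, this is $e^{O(\mu)}\bP_B(s)$ times the corresponding term of $Q$, also when $i=k$. The pairs leaving $v$ uncovered in one or both matchings give the other terms in the same way. Summed over $s,i,k$, the errors have mean $O(n^{-c})$. It is likely that $S_r$ and $Q$ lie between $n^{-o(1)}$ and $n^{o(1)}$ for all $s$, so Markov's inequality gives the first two claims.

For the last claim, note that $\bP_B^s$ is $\bP_A^s$ conditioned on $v\in U^1\cap U^2$, an event of probability $n^{-o(1)}$. By symmetry $v$ may be taken uniform, and the pinning lemma in $A$ applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{stab}]
\emph{Step 1: the constants $\lambda_r$.} Lemma \ref{flat} gives $\lambda_r\ge1-2\alpha$. For a state of $B$ satisfying that lemma, call the $i$-th point good for $r$ if $\lambda_rG_{r,i}\ge1-\alpha$. Let $\Sigma_r$ be $1-\alpha$ times the corresponding sum in Lemma \ref{poisson}(a). Then
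\[
S_r\ge\Sigma_r,\qquad Q\ge\Sigma_1S_2,\qquad Q\ge\Sigma_2S_1 .
\]
It is likely that such states have $\bP_B$-mass $1-o(1)$. By Jensen's inequality, both $Q$ and $\bar Q$ then have $(-k)$-th $\E_v$-moment at most $(1+C\alpha)^k$, for $2k\le d^5$. By the inequalities of Harris and H\"older, for $1\le k\le d^4$,
\begin{equation}\label{tilt}
\E_v\Big[\frac Q{\bar Q}\Big(\frac{S_2}Q\Big)^k\Big]\le\E_v[S_2]\;\E_v\big[\Sigma_1^{1-k}\bar Q^{-1}\big]\le\lambda_2(1+C\alpha)^k .
\end{equation}
Suppose that $\lambda_1\ge\lambda_2$. If $j$ is special for $r=1$ in $A$, then by Lemma \ref{cavity} it is special in $B$, with $\alpha$ in place of $\alpha/2$. For such states of $B$, \eqref{tilt} gains a factor $\lambda_1^{(1-k)/d}$. Some part is special, and the average of $Y_1^k$ on it is at least $1-o(1)$. By symmetry among the vertices of a part,
\[
1-o(1)\le d\,\lambda_1^{1+(1-k)/d}(1+C\alpha)^k .
\]
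Taking $k=d^4$ gives $\lambda_r\le1+Cd^{-2}$. This proves (a).

\emph{Step 2: second moments.} Let $m_A$ be the average of $Y_J^2$ on $A\cap V_j$. We use symmetry, Lemma \ref{cavity} and \eqref{tilt} with $k=2$; for $J=\{1,2\}$ we use $\E_v(Q\bar Q)^{-1}\le1+C\alpha$ instead. For every integer $l\ge0$ this gives
\[
\bE_Am_A^{l+1}=\bE_A\big[m_B^l\,Y_J(v)^2\big]+o(1)\le(1+Cd^{-2})\,\bE_Bm_B^l+o(1).
\]
This holds for every $T$, so $\limsup\bE_Am_A^l\le(1+Cd^{-2})^l$ for all $l$. Hence the event that one of these averages exceeds $2^{1/d}$ contributes $o(1)$ to the mean of any polynomial in them. In Steps 3 and 4 all conditional means are bounded by such polynomials. We may therefore assume that the averages are at most $2^{1/d}$.

\emph{Step 3: contraction.} Let $K=\lfloor\log\log\log n\rfloor$, and truncate $\mathbb T$ at depth $K$ and cost $K$. Take the conditional expectation of $Y_{\beta_r}$ given the truncated tree, and cap it at $K$. Let $\hat Y_r(u)$ be this function of the neighbourhood of $u$ in the system at hand, or $1$ if the neighbourhood is not a tree. Put $\hat Y_{12}=\hat Y_1\hat Y_2$. Define $\hat G_J$, $\hat S_r$ and $\hat Q=\hat S_1\hat S_2$ from these fields in $B$, with the same $c_{r,i}$.

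The neighbourhoods have expected size $n^{o(1)}$. By the usual exploration, those of two fixed vertices are within $O(n^{-c})$ in total variation of independent trees. So it is likely that the averages of powers of the $\hat Y_J$ are within $o(1)$ of their means. As in \eqref{negmom}, it follows that $\E_v\hat S_r^{-k}\le(1+C\alpha)^k$. The truncation error tends to zero uniformly in $\beta_r$, since $\{Y_\beta:\beta_-\le\beta\le\beta_+\}$ is compact in $L^2$. The fixed point equation now gives
\begin{equation}\label{ref}
1/\hat S_r-\chi_r\hat Y_r(v)\to0,\qquad\chi_r=\hat\lambda_{\beta_r}/\lambda_r,
\end{equation}
in probability. By the moment bounds, this convergence also holds in $L^4$. Define
\[
D^2=\sup_{T,v,J}\ \limsup_{n\to\infty}\ \bE_A\big(Y_J(v)-\hat Y_J(v)\big)^2,
\]
which is finite by Step 2.

Given a state of $B$, let $g^2$ be the largest, over $J$, of the averages of $(G_J-\hat G_J)^2$ over $j$-tuples. The vertices of a uniform tuple are independent, so telescoping gives $\bE_Bg^2\le Cd^2D^2+o(1)$. The Poisson sum $S_r-\hat S_r$ has mean $o(1)$, because $G_r$ and $\hat G_r$ both have average $1+o(1)$. For the same reason, the part of $Q-\hat Q$ indexed by $i\ne k$ has mean $o(1)$. Its kernel $G_{1,i}G_{2,k}-\hat G_{1,i}\hat G_{2,k}$ has $L^2$-norm at most $Cg$. The remaining terms of $Q-\hat Q$ are the diagonal $i=k$ and those containing $\epsilon_r=o(1)$. Since $\int c_r\,d\xi\le2$ and $\int c_rc_{r'}\,d\xi\le C\beta_+$, Mecke's formula yields
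\begin{equation}\label{small}
\E_v(S_r-\hat S_r)^2+\E_v(Q-\hat Q)^2\le C2^{-d}g^2+o(1).
\end{equation}
In both differences, the sum of the absolute values of the terms is increasing, and has second moment at most $Cg^2$. Next,
\begin{align*}
\frac Q{\bar Q}\Big(\frac1Q-\frac1{\hat Q}\Big)^2&=\frac{(Q-\hat Q)^2}{Q\bar Q\hat Q^2},\\
\frac Q{\bar Q}\Big(\frac{S_2}Q-\frac1{\hat S_1}\Big)^2&\le\frac{2(S_2-\hat S_2)^2}{Q\bar Q}+\frac{2(Q-\hat Q)^2}{Q\bar Q\hat S_1^2}.
\end{align*}
The reciprocals of the three denominators are decreasing, and have $d$-th moment at most $2^d$. We combine Lemma \ref{poisson}(b), Lemma \ref{cavity}, \eqref{ref} and \eqref{small}. With $\chi_{12}=\chi_1\chi_2$, we obtain
\[
\Big[\bE_A\big(Y_J(v)-\chi_J\hat Y_J(v)\big)^2\Big]^{1/2}\le Cd\,2^{-d/2}D+C\mu+o(1).
\]
Both $Y_r(v)$ and $\hat Y_r(v)$ have mean $1+o(1)$, so $|\chi_r-1|$ obeys the same bound. Hence $D\le Cd\,2^{-d/2}D+C\mu$, and so $D\le C\mu$.

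\emph{Step 4: conclusion.} Take $A=V$ and $v\in V_1$. Let $Q_\varphi$ be obtained from $Q$ by multiplying each term by $\varphi(\xi_i)$, where $i$ is the point covering $v$ in $M^1$. Terms with $v\in U^1$ are dropped. For the second formula in (b), keep only the terms with $i=k$. By \eqref{insert}, the cost of the point covering $v$ has second moment at most $n^{o(1)}$, so unlikely events remain negligible. By symmetry and Lemma \ref{cavity}, the left side in (b) is $\bE_B[Q_\varphi/\bar Q]+O(\mu)+o(1)$. Now
\[
\Big|\frac{Q_\varphi}{\bar Q}-\frac{\hat Q_\varphi}{\hat Q}\Big|\le\frac{|Q_\varphi-\hat Q_\varphi|}{\bar Q}+\frac{|\hat Q_\varphi|\,|\bar Q-\hat Q|}{\hat Q\bar Q}.
\]
Both differences on the right have $L^2$-norm $O(D)+o(1)$; for $\bar Q-\hat Q$ we use that $\hat Q$ does not depend on $s$. The factor $\hat Q_\varphi$ is bounded in $L^4$, and $1/\hat Q$ and $1/\bar Q$ are bounded in $L^8$. Finally, $\E[\hat Q_\varphi/\hat Q]$ is within $o(1)$ of the tree expectation in (b). This proves (b).

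For (c), take $\varphi(\xi)=\beta_r\xi$ to get $\E\langle X(M^r)\rangle/n=\mathsf w(\beta_r)(1+O(\mu))+o(1)$. The assumed lower bound on the cost gives $\mathsf w(\beta_r)\ge0.8\,e^{d-3}$, so $\beta_r\le\beta_+/2$ by \eqref{kappa}. By regularity it is likely that $\psi'(X(M^r)-w_rn)<\beta_+$, and then $X(M^r)\le w_rn+n^{3/4}$. Since $\E\langle X(M^r)^2\rangle\le n^{2+o(1)}$, the mean cost is at most $w_rn+o(n)$, and (c) follows.
\end{proof}

\subsection{The leading order}\label{s:first}

\begin{lem}\label{entropy}
Let $\iota>0$, and let $\bar w$ be large enough. For all large $n$, we have $|F_n(w)-\sigma(w)|\le\iota$ for all $w\le\bar w$ with $\sigma(w)\ge2\iota$.
\end{lem}

\begin{proof}
We first treat $w=\bar w$ by a greedy construction. Put $x=\bar w^{-1/d}$, $N=\lfloor(1-x)n\rfloor$ and $k_i=(n/(n-i+1))^{d-1}\le x\bar w$ for $i\le N$. Take positive integers $j_1,\dots,j_N$. Successively cover the $i$-th vertex of $V_1$ by its $j_i$-th cheapest point avoiding the covered vertices. Then complete the matching optimally. Distinct sequences give distinct perfect matchings.

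The $N$ greedy costs are independent Gamma variables of means $k_ij_i$. The completion has mean cost at most $C_dx\bar wn$, by \eqref{fknp}. So if $\sum k_ij_i\le(1-3C_dx)\bar wn$, the total cost is at most $\bar wn$ with probability at least $1/2$. The number of such sequences is at least the volume of the simplex $\{y\ge0:\sum k_iy_i\le(1-3C_dx-x)\bar wn\}$, which is
\[
\frac{((1-3C_dx-x)\bar wn)^N}{N!\prod k_i}=\exp\big(n[\sigma_0(\bar w)-O_d(x\log\bar w)]\big).
\]
With probability at least $1/3$, a quarter of these sequences succeed, and each success contributes at least one to $Z$. By \eqref{var} and Lemma \ref{annealed}(a), for large $n$,
\[
|F_n(\bar w)-\sigma(\bar w)|\le\iota_0=O_d(\bar w^{-1/d}\log\bar w).
\]
For large $\bar w$, we have $\iota_0<\min(\iota,\gamma(\bar w))/2$.

The $F_n$ are uniformly Lipschitz. Let $F$ be a subsequential limit, and consider a compact interval on which $F>\max(0,\sigma_0-\gamma)$. Take $H=0$, and give both matchings the same parameters $(w,z)$, with $w$ in this interval. By Lemma \ref{crit}(a), for every $\delta>0$ the costs below $(1-\delta)wn$ have exponentially small probability. The other matchings have weight at most $e^{\delta n}$. So Lemma \ref{crit}(b) applies, and the parameters are liquid.

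By Lemma \ref{regular} and Proposition \ref{stab}(c),
\[
\partial_w\,n^{-1}\E\log Z(w,z)=\mathsf w^{-1}(w)+o(1)
\]
outside a set of $(w,\log z)$ of measure $o(1)$. This derivative is bounded, so integration shows that $F-\sigma$ is constant on the interval. Recall that $\sigma_0-\sigma\le2/w<\gamma(w)/2$. As $w$ decreases from $\bar w$, the condition $F>\max(0,\sigma_0-\gamma)$ therefore persists as long as $\sigma(w)\ge2\iota$. On that range $|F-\sigma|\le\iota_0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{first}]
A perfect matching of cost at most $wn$ has weight at least one. So the bound on their number follows from Lemma \ref{entropy} and \eqref{var}. Choose $w$ with $\sigma(w)=2\iota$. Lemma \ref{crit}(a) with $\delta=7\iota$ shows that $W_1>(1-7\iota)wn$ is likely.

For the upper bound, choose regular parameters with $H=0$ and $2\iota\le\sigma(w)\le3\iota$. They are liquid, as in the previous proof. By Proposition \ref{stab}(a) and the proof of (c), it is likely that some matching has cost at most $wn+o(n)$ and at least $(1-6z_n)n$ points. By Lemma \ref{patch} in the appendix, $W_1\le wn+o(n)+6z_nn\log^{11}n=wn+o(n)$ with probability tending to one. Now let $\iota\to0$.
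\end{proof}

\subsection{Rigidity of overlaps}
Let $\varphi$ be $1$-Lipschitz with $|\varphi|\le1$. Let $\Omega(M^1,M^2)$ be the sum of $\varphi(\xi_a)$ over either $M^1$ or $M^1\cap M^2$. Let $\Omega_*$ be the corresponding tree expectation in Proposition \ref{stab}(b), at $\beta_1=\beta_2=\beta_*$.

\begin{lem}\label{key}
For every $\varepsilon>0$ there is $\delta>0$ such that, with probability tending to one, no two distinct perfect matchings of cost at most $e^\delta w_*n$ have $\Omega\ge(\Omega_*+\varepsilon)n$.
\end{lem}

\begin{proof}
We choose $\mu$ small in terms of $\varepsilon$, then $\delta$ small in terms of $\mu\varepsilon$, and then $\bar w$ large in terms of $\delta$. Suppose that such a pair exists with probability at least $c_0>0$ along a subsequence.

Let $I=[e^{11\delta}w_*,e^{12\delta}w_*]$. On $I$ we have $\sigma_0\le\gamma$. By Lemma \ref{annealed}(b), computed as in \eqref{rate}, the following is likely for $w_1,w_2\in I$ and $w'=\max_r(1+2\gamma(w_r))w_r$:
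\begin{equation}\label{gap}
\text{any two members of $\cM(w')$ are close, or share at most $\min_r\eta(w_r)n$ points.}
\end{equation}
By Lemma \ref{annealed}(c), distinct perfect members then share at most $n/10$ points.

\emph{Many bad pairs.} Let $N$ count the pairs of distinct perfect matchings in $\cP$ with costs at most $e^{11\delta}w_*n$ and $\Omega\ge(\Omega_*+\varepsilon/2)n$. Take $p=e^{-10\delta}$. A pair as in the statement, found in $\cP^{(p)}$, comes from one of these $N$ pairs, because rescaling changes $\Omega$ by $O_d(\delta n)$. Each of them survives with probability at most $p^{1.9n}=e^{-19\delta n}$. Hence $N\ge e^{19\delta n}/n$ with probability at least $c_0/2$.

Now consider \eqref{pair} with
\[
H=\mu\min\big(\varepsilon n/2,\,(\Omega-\Omega_*n)_+\big)
\]
and regular parameters with $w_1,w_2\in I$; these exist by Lemma \ref{regular}. The $N$ pairs maximize $H$. By \eqref{var}, it is therefore likely that
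\begin{equation}\label{lower}
\mathcal Z\ge e^{\mu\varepsilon n/2+19\delta n-o(n)}.
\end{equation}

\emph{The parameters are liquid.} We have $\sigma(w)\le\beta_*(w-w_*)$ and $\beta_*w_*\le1+\beta_*$. So Lemma \ref{entropy} gives $F_n(w_r)\le12.9\,\delta$, and $Z(w_r,z_r)\le e^{13\delta n}$ is likely. Since $\bar w$ is large, every weight $\omega_r=\omega_{w_r,z_r}$ is at most $e^{\delta n/2}$. By \eqref{lower},
\begin{equation}\label{dom}
\bP\le e^{-19\delta n+o(n)}\,\omega_1\otimes\omega_2,\qquad\bP(M^r=M)\le e^{-6\delta n+o(n)}\omega_r(M).
\end{equation}
Thus Lemma \ref{crit}(b) applies with $\phi=5\delta$. By \eqref{dom} and Lemma \ref{annealed}(c), close pairs in $\cM(w')$ have $\bP$-probability at most $e^{-5\delta n}$. With \eqref{gap}, this gives the third requirement in \eqref{liquid}.

\emph{The contradiction.} By \eqref{dom} and Lemma \ref{crit}(a), we have $X(M^r)\ge(1-16\delta)w_rn$ with probability tending to one. Proposition \ref{stab}(c) gives $\mathsf w(\beta_r)=w_*+O(\mu+\delta)+o(1)$. So $\beta_1$ and $\beta_2$ are near $\beta_*$. The tree expectations are continuous in $(\beta_1,\beta_2)$, because $Y_\beta$ is continuous in $L^2$. By Proposition \ref{stab}(b), for large $n$,
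\[
\E\langle\Omega\rangle\le(\Omega_*+\varepsilon/8)n .
\]
On the other hand, \eqref{lower} makes it likely that
\[
\bP(H\le\mu\varepsilon n/4)\le e^{(7\delta-\mu\varepsilon/4)n+o(n)}\longrightarrow0 .
\]
As $|\Omega|\le n$, this gives $\E\langle\Omega\rangle\ge(\Omega_*+\varepsilon/4-o(1))n$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
By Proposition \ref{first} we may replace $W_1$ by $w_*n$. Lemma \ref{key} with $\varphi=\pm1$ gives the claim on $|M\cap M'|$. Choose $L\ge1$ with $\E\sum_i(\xi_i-L)_+p_i(\beta_*)\le\varepsilon/8$, and apply the lemma to $\varphi=\pm(\xi\wedge L)/L$. For small $\delta$, all the pairs in question satisfy
\[
\frac1n\sum_{M}\xi\wedge L\ge w_*-\frac\varepsilon4,\qquad\Big|\frac1n\sum_{M\cap M'}\xi\wedge L-\kappa(\beta_*)\Big|\le\frac\varepsilon4 .
\]
Since $X(M)\le(w_*+\varepsilon/4)n$, the first bound gives $\sum_M(\xi-L)_+\le\varepsilon n/2$. The second bound then gives the claim on $X(M\cap M')$.
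\end{proof}

\section*{Appendix: completing an almost perfect matching}

Let $W(A,m)$ be the least cost of a matching with $m$ points inside $A\subset V$. The exchange of one uncovered vertex at a time in the proof below is borrowed from Johansson, Kahn and Vu \cite{JKV}.

\begin{lem}\label{patch}
With probability tending to one, for all $n/2\le m<n$ with $W(V,m)\le n\log n$,
\[
W(V,m+1)\le W(V,m)+\log^{11}n .
\]
\end{lem}

\begin{proof}
Put $k=\lceil\log^2n\rceil$. Fix $m$, $j$ and a set $B$ with $|V\setminus B|\le d$. Call $v\in B\cap V_j$ \emph{rich} if at least $n^{d-1}/k^4$ of the $j$-tuples $\bu\subset B$ satisfy
\[
W(B-v-\bu,m-1)\le W(B,m)+k^4 .
\]
Let $\mathcal B$ be the event that $W(B,m)\le2n\log n$ and fewer than $n/8$ vertices are rich. We claim that $\PP(\mathcal B)\le(C/k)^k$.

Call a point $(v,\bu,\xi)$ \emph{marked} if $\xi\le k^4$ and $\bu$ is among the $\lceil n^{d-1}/k^4\rceil$ tuples with the smallest values of $W(B-v-\bu,m-1)$, ties being broken by a fixed order. These values do not involve the points at $v$. So the number of marked points at $v$ is Poisson with mean at most $2$. By H\"older's inequality, the expected number of sets of $k$ marked points at distinct vertices of $V_j$ is at most $\binom nk(k+2)^k$.

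On $\mathcal B$, an optimal matching has at least $n/8$ points of cost at most $k$ whose vertex in $V_j$ is not rich. Choose $k$ of them, and raise their costs by arbitrary amounts in $[0,k^3]$. The cost of the matching rises by at most $k^4$, and no value $W(\cdot,\cdot)$ decreases. Since the chosen vertices were not rich, all $k$ chosen points are marked in the new configuration.

Now apply the multivariate Mecke formula to both counts, fixing the edges of the $k$ points and the rest of $\cP$. The cost vectors for which the points can be chosen as above have volume at most $k^k$. If there is such a vector, those for which all $k$ points are marked have volume at least $k^{3k}$. Hence
\[
\PP(\mathcal B)\binom{\lfloor n/8\rfloor}k\le k^{-2k}\binom nk(k+2)^k,
\]
which proves the claim.

Let $u\in V_j\setminus B$. The points at $u$ are independent of those inside $B$. So, for a given rich $v$, except with probability $e^{-k}$ the vertex $u$ has a point of cost at most $k^5$ whose tuple is one of those making $v$ rich. In that case
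\begin{equation}\label{swap}
W(B+u-v,m)\le W(B,m)+2k^5 .
\end{equation}
Likewise, except with probability $e^{-8^{1-d}k}$, a given $u\in V_1$ has a point of cost at most $k$ whose tuple is among the $\lceil(n/8)^{d-1}\rceil$ with the smallest values of $W(V-u-\bu,m)$. There are only polynomially many choices of $m,j,B,u,v$. We may thus assume that none of these exceptions, and no event $\mathcal B$, occurs.

Take $v_1\in V_1$ uncovered by an optimal matching of size $m$. Suppose that $A=V-v_1-\dots-v_{j-1}$ satisfies $W(A,m)\le W(V,m)+2(j-2)k^5$. An optimal matching in $A$ leaves some $u\in V_j$ uncovered, so $W(A-u,m)=W(A,m)$. By \eqref{swap} with $B=A-u$, at least $n/8$ vertices $v_j\in V_j$ satisfy $W(A-v_j,m)\le W(A,m)+2k^5$. After the steps $j=2,\dots,d$, at least $(n/8)^{d-1}$ tuples $\bu$ satisfy $W(V-v_1-\bu,m)\le W(V,m)+2dk^5$. One of them is joined to $v_1$ by a point of cost at most $k$. Adding this point proves the lemma.
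\end{proof}

\end{document}
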